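\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Finiteness for singular mean field equations]{Finiteness of the bifurcation diagram of mean field equations with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
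\keywords{Singular mean field equations, bubbling solutions, quantized sources, non-simple blowup, o-minimality}

\begin{abstract}
We consider singular mean field equations with real analytic data on a compact Riemann surface. We prove that, for bounded $\rho$, all solutions are determined by a fixed finite number of Fourier coefficients and form a set which is definable in an o-minimal structure. Hence the solution set has a uniformly bounded number of components and changes its topology only finitely often, and the isolated bubbling solutions lie on finitely many branches. No non-degeneracy is assumed. Quantized sources, non-simple blowup and critical values of $\rho$ are included.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the set of all solutions of
\begin{equation}\label{main}
\Delta_g v+\rho\Big(\frac{he^v}{\int_Mhe^v\,d\mu}-1\Big)=\sum_{j=1}^N4\pi\alpha_j(\delta_{q_j}-1)\quad\text{in }M.
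\end{equation}
Here $(M,g)$ is a compact connected Riemann surface of area $1$, the function $h$ is positive, the points $q_j$ are distinct, and $\alpha_j>-1$. The equation describes conical metrics, vortex condensates and the mean field limit of point vortices. For non-critical $\rho$ its Leray--Schauder degree is known \cite{CL}. The actual number of solutions is much harder to control, because solutions escape to infinity by bubbling when $\rho$ approaches a critical value.

Uniqueness theorems for bubbling solutions were developed to address this counting problem. Following Lin--Yan \cite{LY}, Bartolucci--Jevnikar--Lee--Yang \cite{BJLY} treated regular blowup points. Non-quantized sources were treated by Wu--Zhang \cite{WZ}, in \cite{BJLY2}, and most generally by Bartolucci--Yang--Zhang \cite{BYZ}; see also \cite{WZou}. These theorems require a non-degenerate critical point of the Kirchhoff--Routh function and the non-vanishing of a coefficient such as $L(\mathbf p)$. Quantized sources, that is, positive integers $\alpha_j$, allow non-simple blowup \cite{KL,BT2} and were left open in \cite{WZ}. For them there are results on the disk \cite{CLLW,GL}. Global counting or finiteness theorems are known for constant curvature \cite{CZ,Tan}, where the equation reduces to a linear ODE. For general $h$, even analytic, these works leave open whether infinitely many branches can bubble at one critical value, and whether infinitely many isolated solutions can exist at that value. We exclude both possibilities by describing the whole solution set.

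Let $G$ be the Green's function, with $-\Delta_gG(\cdot,p)=\delta_p-1$ and mean zero, and put $H=h\prod_je^{-4\pi\alpha_jG(\cdot,q_j)}$. Adding $4\pi\sum\alpha_jG(\cdot,q_j)$ and a constant to $v$ turns \eqref{main} into
\begin{equation}\label{eq}
\Delta_gu+\rho(He^u-1)=0,\qquad\int_MHe^u\,d\mu=1,\qquad u\in H^1\cap C^0(M).
\end{equation}
Its solutions are the normalized critical points of $I_\rho(u)=\frac12\int|\nabla u|^2+\rho\int u-\rho\log\int He^u$.

Throughout, $g$ is real analytic and the $q_j,\alpha_j$ are fixed. The function $h=h_a$ may depend on a parameter $a$ in a closed cube $\mathcal A$, possibly a point. It is positive and real analytic on a neighborhood of $M\times\mathcal A$. Fix any $\bar\rho>0$. Let $\cS(\rho,a)$ be the set of solutions of \eqref{eq}, with the uniform topology, and let
\[
\cS=\{(\rho,a,u):0\le\rho\le\bar\rho,\ a\in\mathcal A,\ u\in\cS(\rho,a)\}.
\]
Let $e_0=1,e_1,\dots$ be an orthonormal basis of eigenfunctions of $\Delta_g$, and put $\hat u_i=\int_Mue_i\,d\mu$.

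An o-minimal structure is a family of subsets of the spaces $\R^n$, called definable. It contains the semialgebraic sets and is closed under Boolean operations, products and projections, and its subsets of $\R$ are finite unions of points and intervals. We refer to \cite{vdD}.

\begin{thm}\label{T1}
There is $n_0$ such that
\[
\Theta(\rho,a,u)=(\rho,a,\hat u_0,\dots,\hat u_{n_0})
\]
is a homeomorphism of $\cS$ onto a closed subset of Euclidean space which is definable in an o-minimal structure. Every $\hat u_i$ is a definable function on this set.
\end{thm}

In particular, two bubbling solutions with the same parameters coincide as soon as their first $n_0+1$ Fourier coefficients do. The geometric consequences are as follows.

\begin{thm}\label{T2}
{\rm(i)} Each $\cS(\rho,a)$ is homeomorphic to a semialgebraic set, and only finitely many homeomorphism types occur for $\rho\le\bar\rho$, $a\in\mathcal A$. Hence the number of connected components, the number of isolated solutions and the number of critical values of $I_\rho$ are bounded by a constant independent of $\rho$ and $a$.

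{\rm(ii)} Fix $a$. There are $0=\rho_0<\dots<\rho_s=\bar\rho$ such that over each $(\rho_{i-1},\rho_i)$ the sets $\cS(\rho,a)$ form a trivial bundle whose fiber is a compact polyhedron. In particular the number of solutions is constant there, and the isolated solutions form finitely many continuous branches. At each end a branch either converges uniformly or blows up with a unique limit of $\rho He^u$.

{\rm(iii)} Fix $a$, and let $u_n$ be bubbling solutions with $\rho_n\le\bar\rho$ and $\rho_nHe^{u_n}\rightharpoonup\nu$. Then there is a continuous path of solutions which blows up with the same limit $\nu$, and along which $\rho$ is strictly monotone or constant.
\end{thm}

It is necessary to count components and not solutions, since on the round sphere with $h=1$, $N=0$ and $\rho=8\pi$ the solutions form a non-compact three-dimensional family. Our bounds are not effective, and we do not decide when a given configuration carries exactly one branch. Analyticity is used throughout, and the sources are not allowed to collide.

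The same method applies to the Dirichlet problem
\begin{equation}\label{dir}
\Delta w+\rho\frac{He^w}{\int_\Omega He^w}=0\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^2$ is a smooth bounded domain, $q_j\in\Omega$, the function $h_a$ is positive and analytic near $\overline\Omega\times\mathcal A$, and $H$ is defined with the Dirichlet Green's function. Put $u=w-\log\int He^w$ and $\hat u_0=u|_{\partial\Omega}$. For $i\ge1$ put $\hat u_i=\int_\Omega we_i$, where $e_i$ now runs through the monomials.

\begin{thm}\label{T3}
Theorems \ref{T1} and \ref{T2} hold for \eqref{dir}, with the corresponding functional. If $\Omega$ is simply connected, then the set of all $(\lambda,w)$ with $\lambda\ge0$ and
\[
-\Delta w=\lambda he^w\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega
\]
is homeomorphic to a semialgebraic set, and it is a trivial bundle over each of the intervals complementary to a finite set of values of $\lambda$.
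\end{thm}

The last statement fails in dimensions $3$ to $9$, where the diagram on a ball has infinitely many turning points \cite{JL}.

The proof does not identify a leading term, which may not exist. Near any bubble tree we reduce \eqref{eq} exactly to finitely many equations in finitely many bounded variables and the lengths $L_j$ of the necks. For this we match Cauchy data, as in the constructions of Baraket--Pacard \cite{BP}. The equations extend holomorphically to complex $L_j$ and have expansions in $L_j^ie^{-\nu L_j}$, which we do not assume to converge. We then prove a finiteness theorem for all such systems. Non-simple blowup produces necks of unrelated lengths, so several scales must be handled together.

In one variable these functions are Ilyashenko's almost regular germs, and the use of the Phragm\'en--Lindel\"of principle comes from his work on limit cycles \cite{Il}. O-minimality for expansions without logarithms is due to Kaiser--Rolin--Speissegger \cite{KRS}. We also borrow elimination by Weierstrass division from Denef--van den Dries \cite{DvdD}, complex continuation of Hardy fields from Kaiser--Speissegger \cite{KS}, and the passage to uniform bounds from Khovanskii \cite{Kh} and Lion \cite{Lion}. Two recent preprints are close in spirit. The first \cite{OAI} bounds the number of limit cycles by separating asymptotic expansions on nested complex domains. The second \cite{Tree} studies energies near a two-sphere bubble tree through a finite decomposition of zero sets depending on a long cylinder. No result of these two preprints is used here.

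Section \ref{S2} collects the known blowup estimates and some function theory. Section \ref{S3} contains the finiteness theorem, and Section \ref{S4} the analysis of the necks. Theorem \ref{T1} is proved in Section \ref{S5}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S6}.

\section{Preliminary estimates}\label{S2}

\subsection{Known results}
Put $\alpha_p=\alpha_j$ if $p=q_j$, and $\alpha_p=0$ otherwise.

\begin{thmA}[\cite{BM,LS,Li,BT1,BCLT,BMo,KL,BT2}]\label{TA}
Every sequence $(\rho_n,a_n,u_n)$ in $\cS$ has a subsequence which either converges in $\cS$ or behaves as follows. The averages $\bar u_n$ tend to $-\infty$. For a finite set $\Sigma\neq\emptyset$,
\[
\rho_nHe^{u_n}\rightharpoonup\sum_{p\in\Sigma}8\pi(1+\alpha_p)\delta_p,\qquad u_n-\bar u_n\to\sum_{p\in\Sigma}8\pi(1+\alpha_p)G(\cdot,p),
\]
the second limit being locally uniform off $\Sigma$. Let $p\in\Sigma$ and $\alpha=\alpha_p$, and take a conformal coordinate centered at $p$. There are $\varepsilon_n\to0$ and $z_n\to0$, with $z_n=0$ if $\alpha\ne0$, such that $U_n(\zeta)=u_n(z_n+\varepsilon_n\zeta)+2(1+\alpha)\log\varepsilon_n$ satisfies one of the following.

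{\rm(a)} $U_n$ converges locally uniformly to an entire solution of $\Delta U+c|\zeta|^{2\alpha}e^U=0$ of mass $8\pi(1+\alpha)$. Such a solution has the form $c_1-2\log(c_2+|\zeta^{1+\alpha}-b|^2)$, with $b=0$ if $\alpha\notin\mathbb Z$.

{\rm(b)} $\alpha$ is a positive integer, and $U_n$ concentrates mass $8\pi$ at each of $\alpha+1$ distinct points $\zeta_j\ne0$. Away from them $U_n-c_n\to-4\sum\log|\zeta-\zeta_j|$ locally uniformly, with $c_n\to-\infty$. At each $\zeta_j$ a further rescaling behaves as in {\rm(a)} with $\alpha=0$.
\end{thmA}

\begin{thmA}[Wilkie \cite{Wi}; see also \cite{FS}]\label{TB}
Expand the ordered real field by a family of everywhere defined $C^\infty$ functions. Suppose that for every quantifier-free definable set $A\subset\R^{m+n}$ the number of components of the fibers $A_t$, $t\in\R^m$, is bounded. Then the expansion is o-minimal.
\end{thmA}

\subsection{Almost regular maps}
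For $c\ge1$ let $\Pi_c=\{L\in\C:\Re L>c|L|^{1/2}\}$. A \emph{box} is a set $\mathbf X\times\Pi_{c_1}\times\dots\times\Pi_{c_k}$, where $\mathbf X$ is a finite product of open balls with real centers in complexified Banach spaces. Its points are written $(x,L)$, and the $L_j$ are called neck variables. A \emph{smaller box} is obtained by decreasing all radii and increasing all $c_j$. It has positive distance from the complement of the original box. A map is \emph{real} if it takes real values at real points.

We define \emph{almost regular} maps from a box to a Banach space by induction on $k$. Such a map $f$ is holomorphic, it is bounded on smaller boxes, and for all $j$ and $K$
\[
f=\sum_{\nu,i}f_{\nu,i}\,L_j^ie^{-\nu L_j}+O(e^{-K\Re L_j})\quad\text{on each smaller box.}
\]
The sum is finite, $\nu\ge0$, and $i=0$ if $\nu=0$. The $f_{\nu,i}$ are almost regular on the box with $L_j$ omitted. In particular $f=f_\infty(x)+O(e^{-c\min\Re L_j})$ for some $c>0$.

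\begin{lem}\label{ift}
Almost regular maps are stable under sums, products and differentiation. If $F(x,u,L)$ and $u(x,L)$ are almost regular and $u$ takes values in a smaller ball, then $F(x,u(x,L),L)$ is almost regular. If $F(x,\cdot,L)$ always maps $\|u\|<r$ into $\|u\|\le r/2$ with Lipschitz constant at most $1/2$, then its fixed point is almost regular.
\end{lem}

\begin{proof}
The first claim follows from Cauchy's estimates. For the others we use induction on $k$. Fix $j$, and denote limits as $L_j\to\infty$ by the subscript $0$. For the composition, expand $F$ in $L_j$ and apply Taylor's formula at $u_0$ to the coefficients.

For the fixed point $u$, the fixed point $u_0$ of $F_0$ and the operator $T=(1-\partial_uF_0(u_0))^{-1}$ are almost regular by induction. Also $u-u_0=O(e^{-c\Re L_j})$. For large $\Re L_j$ the iterates $u_{i+1}=u_i+T(F(u_i)-u_i)$ have expansions by Taylor's formula, and $u-u_i=O(e^{-(i+1)c\Re L_j})$. Where $\Re L_j$ is bounded there is nothing to prove.
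\end{proof}

\subsection{Hardy fields on Dini domains}
A \emph{Dini function} is a bounded nonincreasing function $\omega\ge0$ with $\int_1^\infty\omega(r)\,dr/r<\infty$. A \emph{Dini domain} is a set
\[
\{\tau:\Re\tau>\phi(|\Im\tau|)\},\qquad\phi(y)=C+\int_0^y\omega,\quad C>0.
\]
The function $\phi$ is concave and $\int_1^\infty\phi(y)y^{-2}dy<\infty$. These domains generate a filter. The same filter is generated by the sets
\begin{equation}\label{polar}
\{|\tau|>R,\ |\arg\tau|<\pi/2-\omega(|\tau|)\},
\end{equation}
because $\phi(y)\ge y\omega(y)$ and $\phi(r)/r$ is a Dini function for $r\ge1$. Germs, limits and the word ``eventually'' refer to this filter when the variable is $\tau$. The filter contains every $\Pi_c$, and each of its members contains the unit neighborhood of another.

\begin{lem}\label{PL}
A bounded holomorphic function on a Dini domain which is $O(e^{-K\tau})$ on the real axis for every $K$ is zero.
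\end{lem}

\begin{proof}
Put $c_n=16\,\phi(2^n)2^{-n}$ and choose $n_1$ with $\sum_{n\ge n_1}c_n\le1$. For $\Re\sigma>0$ let
\[
\chi(\sigma)=\sigma+R+\sum_{n\ge n_1}c_n\frac{2^n\sigma}{2^n+\sigma}.
\]
All terms have nonnegative real part, and $|\chi|\le R+2|\sigma|$. If $2^n\le|\sigma|<2^{n+1}$ with $n\ge n_1$, then $\Re\chi\ge R+4\phi(2^n)$, whereas $\phi(|\chi|)\le\phi(R)+4\phi(2^n)$. So for large $R$ the map $\chi$ sends the half-plane into the domain, and $\chi(\sigma)\ge\sigma$ for real $\sigma$. On the half-plane the assertion is the classical Phragm\'en--Lindel\"of principle.
\end{proof}

By a \emph{Hardy field} we mean a field $\cH\supset\R(\tau)$ of germs of real holomorphic functions which is closed under $d/d\tau$, and in which every element has a limit in $\R\cup\{\infty\}$ along the filter. A nonzero element has eventually no zeros. Limits can be computed along any real sequence tending to $+\infty$.

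\begin{lem}\label{hardy}
Let $\cH$ be a Hardy field and $0\ne g\in\cH$.

{\rm(i)} If $\log|g|=o(\tau)$ along a real sequence tending to $+\infty$, then $\log|g|=o(\Re\tau)$.

{\rm(ii)} If $g\to+\infty$ on the real axis and $g=O(\tau)$, then $g(\tau)$ is eventually in every Dini domain.

{\rm(iii)} If $g\ge c\tau$ on the real axis, $c>0$, then the inverse of $g$ extends to a holomorphic germ which is eventually in every Dini domain. Hence $\cH\circ g^{-1}$ is a Hardy field.

{\rm(iv)} Let $P\in\cH[Y]$ be irreducible. Its roots are holomorphic germs, and a root which is real at arbitrarily large real points generates a Hardy field over $\cH$.
\end{lem}

\begin{proof}
Write $\partial=\tau\,d/d\tau$. Nonzero elements $e\in\cH$ with $e\to0$ obey a dichotomy.

\emph{If $\int^\infty|e(r)|\,dr/r<\infty$, then eventually $|e(\tau)|\le\omega(|\tau|)$ for a Dini function $\omega$.} This is clear if $\tau e$ has a finite limit. Otherwise $\partial e/e$ has a limit in $[-1,0]$. Integration along circular arcs gives $|e(\tau)|\le C|e(|\tau|)|$, and $|e(r)|$ is eventually monotone.

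\emph{If the integral diverges, then $\Re e$ eventually has the sign of $e$ on the real axis.} Indeed $\partial e/e\to0$ in this case, so $\arg(\pm e)\to0$.

(i) We have $b=g'/g\to0$. The first case applies to $\partial b$, so integration along arcs gives $|\Im b|\le\omega(|\tau|)$ for some Dini function $\omega$. Choose a Dini domain on whose closure this holds and $|b|\le\epsilon$. Integrate $b$ along its boundary up to height $\Im\tau$, and then horizontally. This gives
\[
|\log|g(\tau)||\le C+\epsilon\Re\tau+\int_0^{|\Im\tau|}\omega,
\]
which is eventually at most $2\epsilon\Re\tau$.

(ii) and (iii). Put $\chi=\partial g/g$ in (ii), and $\chi=g/\partial g$ in (iii). Then $\chi\to c_0\in[0,1]$. If $c_0=1$, the growth assumption on $g$ shows that $\int^\infty(\chi-1)\,dr/r$ does not diverge to $+\infty$. The dichotomy then gives $\Re\chi\le1+\omega(|\tau|)$.

In (ii) we have $\arg g(re^{iv})=\int_0^v\Re\chi$. If $c_0<1$, then $g$ stays in a proper subsector of the half-plane. If $c_0=1$, then $|\arg g|\le|\arg\tau|+2\omega(|\tau|)$ and $|g|\ge|\tau|^{1/2}$. Since $\omega_1(r^{1/2})$ is a Dini function whenever $\omega_1$ is, the claim follows from \eqref{polar}.

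In (iii) we continue $\tau=g^{-1}(\sigma)$ along the arcs $\sigma=re^{iv}$ by solving $d\log\tau/dv=i\chi(\tau)$. Along an arc $\log|\tau|$ changes by a bounded amount. The same two estimates, with $\sigma$ as the independent variable, keep $\tau$ inside any prescribed set \eqref{polar} when $\sigma$ is in a suitable set of this form. So the continuation exists there.

(iv) The discriminant has eventually no zeros and Dini domains are simply connected, so the roots are holomorphic and distinct. A root which is real at one large real point is therefore real. The field it generates is closed under differentiation. Any element of this field satisfies a polynomial equation over $\cH$. After division by a dominant coefficient the polynomial tends to a nonzero real polynomial. So the cluster set of the element is finite. It is also connected, hence a point.
\end{proof}

\section{Zero sets of almost regular functions}\label{S3}

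The notation of this section is independent of the rest of the paper. Fix a box in which $\mathbf X$ is a finite-dimensional polydisc, and finitely many further variables $y_i\in\C$, called polynomial variables. Write $z=(x,L,y)$. Let $\cR$ be the real algebra generated by the real almost regular scalar functions, the $L_j$, the $e^{\nu L_j}$ with $\nu\in\R$, and the $y_i$. It is closed under differentiation. Over smaller boxes its elements are $O(\Lambda^C)$, where
\[
\Lambda=2+\sum|e^{L_j}|+\sum|y_i|^2 .
\]
A \emph{cell} is the closure of the set of real points lying over a smaller box.

Fix a nonprincipal ultrafilter on $\mathbb N$. The phrase ``almost all $n$'' and all limits of sequences refer to it. Let ${}^*\R$ be the field of real sequences modulo the ultrafilter. A \emph{point} is a sequence $p=(p_n)$ in some cell. Put
\[
I(p)=\{f\in\cR:f(p_n)=0\text{ for almost all }n\}.
\]
Let $\dim p$ be the dimension over ${}^*\R$ of the space of tangent vectors annihilated by all $df(p)$, $f\in I(p)$.

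\begin{prop}\label{key}
Every point $p$ has the following properties.

{\rm(N)} For almost all $n$, all elements of $I(p)$ vanish at $p_n$.

{\rm(D)} If $p$ is not equal to a constant sequence for almost all $n$, then $\dim p\ge1$.

{\rm(C)} Suppose that $\dim p=1$, and let $\lambda\in\cR$ satisfy $\lambda(p)\to+\infty$ and $L_j(p)=O(\lambda(p))$ for all $j$. Then there are a Hardy field $\cH$ and a curve germ $\gamma$ with $\cR\circ\gamma\subset\cH$ and $\gamma(\lambda(p_n))=p_n$ for almost all $n$. Moreover $\log|g(\lambda(p))|=O(\log\Lambda(p))$ for all $0\ne g\in\cH$.
\end{prop}

In (C), an element of $\cR$ vanishes on $\gamma$ exactly when it lies in $I(p)$. In particular $\lambda\circ\gamma=\tau$.

We shall use the following construction. Given a proper ideal $\mathfrak p\subset\cR$, choose $f_1,\dots,f_r\in\mathfrak p$ having an $r\times r$ Jacobian minor $J\notin\mathfrak p$, with $r$ maximal. (If $r=0$, then $J=1$.) For each variable $z_i$ not used in $J$, let $X_if$ be the Jacobian of $(f_1,\dots,f_r,f)$ with respect to the variables of $J$ and $z_i$. The vector fields $X_i$ span the tangent spaces of the complex manifold $\{f_1=\dots=f_r=0,\ J\ne0\}$. By maximality $X_i\mathfrak p\subset\mathfrak p$. Hence the set $Z(\mathfrak p)$ of common zeros of $\mathfrak p$ with $J\ne0$ is open and closed in this manifold. If $\mathfrak p=I(p)$ and (N) holds, then $Z(\mathfrak p)$ has dimension $\dim p$ and contains almost all $p_n$.

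\begin{lem}\label{cons}
Suppose that Proposition \ref{key} holds for $\cR$. Let $D$ be a cell, and let $V\subset D$ be defined by finitely many equations and weak inequalities from $\cR$.

{\rm(a)} Every subset of $\cR$ has the same zeros in $D$ as some finite subset.

{\rm(b)} Let $\lambda,g\in\cR$. If $p_n$ is a local minimum of $(g,z_1,z_2,\dots)$, in the lexicographic order, on $V\cap\{\lambda=\lambda(p_n)\}$ for almost all $n$, then $\dim p\le1$.

{\rm(c)} If $V'$ is open and closed in $V$, and $g\in\cR$ is positive on $V'$, then $g\ge\Lambda^{-C}$ on $V'$ for some $C$.
\end{lem}

\begin{proof}
(a) Otherwise there are $f_i$ and $p_n$ with $f_1=\dots=f_n=0\ne f_{n+1}$ at $p_n$. This contradicts (N).

(b) For almost all $n$ the real points of $Z=Z(I(p))$ near $p_n$ lie in $V$, since every constraint which is active at $p$ belongs to $I(p)$. Each initial segment of $(\lambda,g,z_1,z_2,\dots)$ has constant rank on $Z$ near $p_n$, since a minor which vanishes at $p$ vanishes on $Z$. If $\dim Z\ge2$, the level set of $\lambda$ in $Z$ is locally a manifold of positive dimension. The first function in the list which is not locally constant on it has nonzero differential at $p_n$. This contradicts minimality.

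(c) Otherwise $g(p_n)<\Lambda(p_n)^{-n}$ for some $p_n\in V'$, and then $\Lambda(p_n)\to\infty$. Replace $p_n$ by the lexicographic minimum on the compact set $V'\cap\{\Lambda=\Lambda(p_n)\}$. Then $\dim p=1$ by (b) and (D). Now (C) with $\lambda=\Lambda$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on the number $k$ of neck variables, for all algebras at once.

For $k=0$ the statements are classical. The functions holomorphic near a closed polydisc form a Noetherian ring \cite{Fr}, which gives (N). After the $y_i$ are compactified, the sets in question are relatively compact and semianalytic. Such a set has finitely many isolated points, which gives (D). If it is a curve, it has finitely many half-branches, parametrized by convergent Puiseux series. This gives (C).

Let $k\ge1$. Enlarging the algebra does not increase $\dim p$, and the proposition for a larger algebra implies it for a smaller one. If some $L_j(p)$ is bounded, we regard $L_j$ as an $x$-variable near its limit and use the induction hypothesis. So we assume that all $L_j(p)\to\infty$, and that $L_k(p)$ is the largest.

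\smallskip
\textbf{Step 1. Removing the longest neck.}
Put $\lambda=L_k$, $\kappa_j=\lim L_j(p)/L_k(p)$ and $\ell_j=L_j-\kappa_j\lambda$. In the coordinates $(x,\ell_1,\dots,\ell_{k-1},\lambda)$ we form a new algebra $\cR^0$. Here $\lambda$ is a polynomial variable. If $\ell_j(p)$ is bounded, $\ell_j$ is an $x$-variable near its limit. Otherwise $\pm\ell_j\in\Pi_{c_j}$ is a neck variable. The induction hypothesis applies to $\cR^0$, and also after adjoining polynomial variables.

Until Step 5, $z$ denotes these coordinates and $\Lambda$ is the weight of $\cR^0$. The projection $\bar p$ of $p$ satisfies $\log\Lambda(\bar p)=o(\lambda)$. Fix a cell $D$ such that $\bar p$ stays at positive distance from its boundary. Fix a smaller box $\mathbf B$, with the variable $\lambda$ adjoined, such that $D$ is at positive distance from its complement.

Call a sequence \emph{small} if it is $O(e^{-c\lambda(\bar p)})$ for some $c>0$. Let $\mathfrak p$ be the ideal of those $f\in\cR^0$ with $f(\bar p)$ small, and choose $f_i,J,X_i$ as above. Near $\bar p$ the first two derivatives of the $f_i$ are at most $e^{o(\lambda)}$, and so is $1/J(\bar p)$. Newton's method gives a real point $q$ with $f_i(q)=0$, which differs from $\bar p$ by a small amount and only in the variables of $J$. An element of $\cR^0$ is small at $q$ exactly when it is small at $\bar p$.

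We claim that $I(q)=\mathfrak p$. By Lemma \ref{cons}(a) there is a sum of squares $g\in\mathfrak p$ with the same zeros in $D$ as $\mathfrak p$. The set $\{g>0\}$ is open and closed in $\{(z,y):z\in D,\ f_i=0,\ yJ=1\}$. Since $g(q)$ is small, Lemma \ref{cons}(c) forces $g(q)=0$. This proves the claim. Put $Z=Z(\mathfrak p)$ and $\lambda_n=\lambda(q_n)$. We have shown:
\begin{equation}\label{alt}
\text{each $f\in\cR^0$ either vanishes on $Z$ or satisfies }\log|f(q)|=o(\lambda_n).
\end{equation}
Also $\dim Z=\dim q\ge1$ by (D).

\smallskip
\textbf{Step 2. Expansions along $Z$.}
Let $b\in\cR^0\setminus\mathfrak p$ be a multiple of $J$, and put $\Lambda_b=\Lambda+|b|^{-2}$. For $0<\theta<1$ let
\[
U(b,\theta)=\{z\in Z\cap\mathbf B:\ \Lambda_b(z)<e^{\theta\Re\lambda},\ |z|^{1/2}<\theta\Re\lambda\}.
\]
This set contains almost all $q_n$. If $b'\notin\mathfrak p$ is a multiple of $b$, then $U(b',\theta')\subset U(b,\theta)$ for small $\theta'$.

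Let $T_d(b,\theta)$ be the ring of real holomorphic functions $f(z,\xi)$ on $U(b,\theta)\times\DD^d$ which are $O(e^{C\Re\lambda})$ and have the following property. For every $K$ there are $\theta_K$ and a finite sum such that
\[
\Big|f-\sum_\nu e^{-\nu\lambda}P_\nu\Big|\le e^{-K\Re\lambda}\ \text{ on }U(b,\theta_K)\times\DD^d,\qquad\nu\in\R,\quad P_\nu\in\cR^0[1/b][\xi].
\]
Call $f$ \emph{flat} if the sum can be taken to be zero for every $K$. If $f$ is not flat, then for some $\nu$, some $\delta>0$ and small $\theta'$,
\begin{equation}\label{lead}
f=e^{-\nu\lambda}\big(P+O(e^{-\delta\Re\lambda})\big)\quad\text{on }U(b,\theta')\times\DD^d,
\end{equation}
where $P\neq0$ is a polynomial in $\xi$ whose nonzero coefficients do not vanish at $q$.

\emph{Claim. For almost all $n$, all flat elements of $T_d(b,\theta)$ vanish identically near $\{q_n\}\times\DD^d$.}

Let $U'$ be the union of the components of $U(b,\theta)$ over which some flat element is not identically zero. Suppose that $q_n\in U'$ for almost all $n$. The set
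\[
\{z\in Z\cap D:\lambda=\lambda_n,\ \Lambda_b\le\Lambda_b(q_n)\}
\]
is compact and contained in $U(b,\theta)$. Let $q_n'$ be the lexicographic minimum of $(\Lambda_b,z)$ on its intersection with $U'$. Adjoin the polynomial variable $y=1/b$, so that the weight becomes $\Lambda_b$. By Lemma \ref{cons}(b) and (D), $\dim q'=1$. Since $\log\Lambda_b(q')=o(\lambda_n)$, property (C) gives a curve $\gamma$ in $Z$ with $\lambda\circ\gamma=\tau$ and $\gamma(\lambda_n)=q_n'$.

By Lemma \ref{hardy}(i), $\log\Lambda_b\circ\gamma=o(\Re\tau)$. Also $\gamma=O(\tau)$. Each $x$-coordinate or neck coordinate of $\gamma$ either converges to a value allowed in $D$ or, by Lemma \ref{hardy}(ii), is eventually in every $\Pi_c$. So $\gamma$ is eventually in every $U(b,\theta')$, at positive distance from the complement of $\mathbf B$.

For $t$ in the unit polydisc, let $\gamma_t(\tau)$ be the image of $\gamma(\tau)$ under the flow of $\sum t_iX_i$ for the time $e^{-\tau}$. The displacement is $O(e^{-\Re\tau/2})$. So $\gamma_t$ is also eventually in every $U(b,\theta')$, uniformly in $t$. If $f$ is flat, Lemma \ref{PL} shows that $f(\gamma_t(\tau),\xi)$ vanishes as a germ. It therefore vanishes on a Dini domain which does not depend on $f$, $t$ or $\xi$. As $t$ varies, $\gamma_t(\lambda_n)$ fills a neighborhood of $q_n'$ in $Z$. This contradicts $q_n'\in U'$ and proves the claim.

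\smallskip
\textbf{Step 3. Three rules.}
Let $\cB$ be a ring of real holomorphic functions on a complex manifold with a real structure, and let $P$ be a sequence of real points. Define $I(P)$ and $\dim P$ as before. We call $\cB$ \emph{good} at $P$ if the following three conditions hold.
\begin{itemize}
\item (N) holds.
\item $\dim P\ge1$.
\item If $\dim P=1$, there is a curve germ $\gamma$ with $\gamma(\lambda_n)=P_n$ for almost all $n$, such that $\cB\circ\gamma$ lies in a Hardy field whose nonzero elements satisfy $\log|g(\lambda_n)|=O(\lambda_n)$.
\end{itemize}

\emph{Rule 1.} Let $\Phi$ be a real holomorphic map which sends $P'$ to $P$ and is locally invertible at the $P_n'$. If $\cB\circ\Phi$ is contained in a ring which is good at $P'$, then $\cB$ is good at $P$. This is immediate.

\emph{Rule 2.} If $\cB$ is good at $P$, then $\cB[y]$ is good at $(P,y)$ for every real sequence $y$.

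If $I(P,y)=I(P)[y]$, then (N) persists and the dimension increases by one. Otherwise choose $m\in I(P,y)$ of least degree among the polynomials whose leading coefficient $c$ is not in $I(P)$. Then $\partial_ym\notin I(P,y)$. Every $f\in I(P,y)$ satisfies $c^ef\in(m)+I(P)[y]$ for some $e$. Hence (N) persists and the dimension is unchanged. If the dimension is one, $y$ is algebraic over the Hardy field, embedded in ${}^*\R$ by evaluation at $\lambda_n$. By Lemma \ref{hardy}(iv), some root of its minimal polynomial takes the values $y_n$ for almost all $n$ and generates a Hardy field. The growth bound passes to algebraic extensions.

\emph{Rule 3.} Suppose that $\cB$ is good at $P$, that $W\in I(P)$, and that $\cB'=\cB+W^2\cB'$. Then $\cB'$ is good at $P$, provided that the curve $\gamma$, if there is one, is eventually in the domain of $\cB'$.

Indeed, $R+W^2Q$ and $R$ have the same value and the same differential wherever $W=0$, and $W\circ\gamma=0$.

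\smallskip
\textbf{Step 4. Every $T_d(b,\theta)$ is good at $(q,\xi)$ for every small real sequence $\xi$.}
We use induction on $d$.

Suppose first that all elements of $I(q,\xi)$ are flat. By \eqref{alt} and \eqref{lead}, this is always so for $d=0$. The claim of Step 2 gives (N) and $\dim(q,\xi)=\dim q+d\ge1$. If this number is one, then $d=0$, and (C) provides a curve $\gamma$ through $q$ and a Hardy field $\cH^0$. By Lemma \ref{hardy}(i), $\log|g|=o(\Re\tau)$ for $0\neq g\in\cH^0$. As in Step 2, $\gamma$ is eventually in every $U(b,\theta')$.

Let $\cH^1$ consist of the real holomorphic germs which for every $K$ are, up to $O(e^{-K\Re\tau})$, finite sums $\sum g_\nu e^{-\nu\tau}$ with $g_\nu\in\cH^0$. By Lemma \ref{PL}, a nonzero element has the form $g_\nu e^{-\nu\tau}(1+O(e^{-c\Re\tau}))$ with $g_\nu\ne0$. So $\cH^1$ is a field whose elements have limits and satisfy the growth bound. It is closed under differentiation by Cauchy's estimates, and it contains $T_0(b,\theta)\circ\gamma$.

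Suppose now that some $f\in I(q,\xi)$ is not flat. Let $P_m$ be the lowest homogeneous part of $P$ in \eqref{lead}. Then $m\ge1$ by \eqref{alt}. After a real rotation of $\xi$, the coefficient $b_1$ of $\xi_d^m$ in $P_m$ does not vanish at $q$. Multiply $b$ by the numerator of $b_1$. Replace $\xi_i$ by $e^{-2\eta\lambda}\xi_i$ for $i<d$, and $\xi_d$ by $e^{-\eta\lambda}\xi_d$. Take $\eta>0$ so small that $(m+1)\eta\le\delta$ and the new sequence $\xi$ is still small. Then decrease $\theta$. By Rule 1 it suffices to treat the new ring $T_d$. In this ring $f$ is a unit times
\[
\xi_d^m+g,\qquad|g|\le e^{-\eta\Re\lambda/2}.
\]

Let $Q_0F$ be the quotient of $F$ in the division by $\xi_d^m$. The operator $Q_0$ is bounded in the supremum norm on $\DD^d$ and preserves polynomials. The series $\sum_i(-Q_0g)^iQ_0F$ is the quotient of $F$ in the division by $\xi_d^m+g$. It lies in $T_d$, because its $i$-th term gains a factor $C^ie^{-i\eta\Re\lambda/2}$. The remainder lies in $T_{d-1}[\xi_d]$.

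Dividing $\xi_d^m$ in this way, we obtain a polynomial $W\in T_{d-1}[\xi_d]$ which is a multiple of $f$ and equals $\xi_d^m+O(e^{-\eta\Re\lambda/2})$. Division by $W^2$ works in the same way, so
\[
T_d=T_{d-1}[\xi_d]+W^2T_d .
\]
The ring $T_{d-1}[\xi_d]$ is good by induction and Rule 2. Its curve, if there is one, satisfies $\xi_d\to0$. So Rule 3 applies.

\smallskip
\textbf{Step 5. Conclusion.}
Put $\Phi(z,\xi)=z+e^{-c\lambda}\xi$, where $z\in U(J,\theta)$ and $\xi\in\DD^r$ is placed in the directions of the variables of $J$. For small $c>0$ we have $\bar p=\Phi(q,\xi)$ with a small sequence $\xi$. The map $\Phi$ is locally invertible there, because $Z$ is locally a graph over the remaining variables.

If $\kappa_j>0$ and $\theta$ is small, then on $U(J,\theta)$
\[
\Re L_j\ge\tfrac12\kappa_j\Re\lambda,\qquad|L_j|^{1/2}\le C\theta\Re\lambda .
\]
So $\Phi$ takes values in a smaller box of $\cR$. Expand a generator of $\cR$ successively in these $L_j$, including $L_k$. Use $e^{-\nu L_j}=e^{-\nu\ell_j}e^{-\nu\kappa_j\lambda}$, and apply Taylor's formula in $e^{-c\lambda}\xi$. This shows that $\cR\circ\Phi\subset T_r(J,\theta)[y]$.

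By Step 4 and Rules 1 and 2, $\cR$ is good at $p$. This gives (N) and (D). If $\dim p=1$ and $\lambda^*$ is any function as in (C), then $\lambda^*\circ\gamma\ge c'\tau$ on the real axis for some $c'>0$. We reparametrize $\gamma$ by Lemma \ref{hardy}(iii). The growth bound in (C) holds because $\lambda_n=L_k(p_n)+o(1)$.
\end{proof}

\begin{cor}\label{omin}
There is an o-minimal structure in which the restriction of every element of every algebra $\cR$ to every cell is definable.
\end{cor}

\begin{proof}
We first show that the number of non-degenerate solutions, in a cell, of a square system $F(z,t)=0$ is bounded independently of $t\in\R^m$. Here the $t_i$ are polynomial variables. For $m=0$ this is (D). Suppose it holds for $m$ parameters, and let $t=(t',t_{m+1})$. Let $\beta$ be the product of the linear functions defining a slightly larger cell. Over the interior of that cell the equations
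\[
F=0,\qquad y\,\beta\det\partial_zF=1
\]
define a closed smooth curve $\Gamma_{t'}$ in the variables $(z,t_{m+1},y)$. The function $t_{m+1}$ is injective on each of its components, so it suffices to bound the number of components. Take any sequence of values of $t'$. By Sard's theorem there is a point from which the squared distance is a Morse function on all the corresponding curves. Each component contains a minimum. This is a non-degenerate solution of the Lagrange system, which has only $m$ parameters. So the number of components is bounded along the sequence.

Next let $F(\cdot,t)$ be a function whose zero set lies in a fixed cell and has at least $s$ components. Split this set into $s$ nonempty relatively open and closed parts. For small $\epsilon>0$ the function $F^2+\epsilon|z|^2$ has a local minimum near the points of least norm of each part. After a small generic linear perturbation it has at least $s$ non-degenerate critical points in a slightly larger cell. Hence $s$ is bounded independently of $t$.

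Finally, compose each real almost regular function with maps $s\mapsto x_0+2rs/(1+s^2)$ and $s\mapsto L_0+s^2$ which parametrize a cell. This gives everywhere defined $C^\infty$ functions. Introduce new variables for subterms, and write $f>0$ as $y^2f=1$. Then every quantifier-free definable set becomes a finite union of projections of zero sets of the kind just considered. Theorem \ref{TB} applies.
\end{proof}

\section{Estimates in the necks}\label{S4}

Let $E=H^{3/2}(S^1;\C)$, which is a Banach algebra. Write $f=\bar f+f^\perp$, where $\bar f$ is the mean over $S^1$, and let $|D|=(-\partial_\theta^2)^{1/2}$. Fix $\beta>0$, and put $\beta_0=\min(\beta,1)$ and $\kappa=\beta_0/8$. Let $W(x,\zeta)$ be a bounded real holomorphic $E$-valued function on $\mathbf X\times\{|\zeta|<2\}$. On the cylinder $[0,L]\times S^1$ we consider
\begin{equation}\label{neck}
\varphi_{tt}+\varphi_{\theta\theta}+f=0,\qquad f=me^{-2\beta t}W(x,e^{t-L})e^\varphi .
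\end{equation}
Define
\[
\cG f(t)=\int_0^t\Big(t'\bar f+\frac{e^{-(t-t')|D|}}{2|D|}f^\perp\Big)dt'+\int_t^L\Big(t\bar f+\frac{e^{-(t'-t)|D|}}{2|D|}f^\perp\Big)dt' .
\]
The solutions of \eqref{neck} with $\bar\varphi(0)=0$ are the solutions of
\begin{equation}\label{fix}
\varphi=\cF(\varphi):=e^{-t|D|}A+e^{-(L-t)|D|}B+\sigma te^{-2\kappa L}+\cG f,
\end{equation}
where $A$ and $B$ have mean zero. The data are recovered from $\varphi$ by
\begin{equation}\label{data}
\begin{gathered}
2A=\varphi^\perp(0)-|D|^{-1}\varphi_t^\perp(0),\qquad 2B=\varphi^\perp(L)+|D|^{-1}\varphi^\perp_t(L),\\
\sigma=e^{2\kappa L}\bar\varphi_t(L).
\end{gathered}
\end{equation}

\begin{lem}\label{necklem}
There is $\delta>0$, depending only on $\beta$ and $\sup\|W\|$, with the following property. If $\|A\|,\|B\|,|m|,|\sigma|<\delta$ and $L>4$, then \eqref{fix} has a unique solution with $\sup_t\|\varphi\|_E\le1$. The Cauchy data of $\varphi$ at both ends, as elements of $H^{3/2}\times H^{1/2}$, extend to real almost regular functions of $(x,A,B,m,\sigma,L)$, with $L\in\Pi_2$. So does
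\begin{equation}\label{moment}
\int_0^L\!\!\int_{S^1}e^{2(t-L)}\,\widetilde W(x,e^{t-L})\,\varphi\,d\theta\,dt
\end{equation}
for every $\widetilde W$ of the same kind as $W$. As $L\to\infty$, the pair $(\varphi^\perp,\varphi_t^\perp)$ tends to $(A+A_*,|D|(A_*-A))$ at $t=0$, and to $(B,|D|B)$ at $t=L$. Here $A_*$ is a bounded holomorphic function with values in $H^{5/2}$.
\end{lem}

\begin{proof}
\textbf{Step 1. Complex lengths.}
Put $q(s)=s+s^2$ and
\[
Q=\{t:\Re t>0,\ |\Im t|<q(\Re t)\},\qquad Q_L=Q\cap(L-Q).
\]
Let $L=X+iY\in\Pi_2$, so that $|Y|<X^2/4$. Then $Q_L$ is the region between the graphs over $0<s<X$ of
\[
y_+=\min(q(s),Y+q(X-s)),\qquad y_-=\max(-q(s),Y-q(X-s)).
\]
For $s<X/4$ the first entries are active, and for $s>3X/4$ the second ones are. So the convex combinations of $y_\pm$ fill $Q_L$ with paths from $0$ to $L$ whose slope is at most $C(1+\min(s,X-s))$.

We define $\cG$ on holomorphic functions on $Q_L$ by integrating along these paths. The real part increases along them, so the semigroups in $\cG$ are contractions. By Cauchy's theorem, applied to each Fourier mode, the result is holomorphic in $(t,L)$. In the supremum norm,
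\[
\|\cG f\|\le C\|e^{\beta t}f\|,\qquad\|\cG f\|\le C|L|^C\|f\| .
\]
So for small $\delta$ the map $\cF$ sends the unit ball into the ball of radius $1/2$, with Lipschitz constant at most $1/2$. The fixed point is holomorphic in all variables. For real $L$ the same contraction argument works on $[0,L]$. The Cauchy data are obtained by linear operations from $A$, $B$, $\sigma$ and the integrals
\begin{equation}\label{ends}
\int_0^L\bar f,\quad\int_0^Lt\bar f,\quad\int_0^Le^{-t|D|}f^\perp,\quad\int_0^Le^{-(L-t)|D|}f^\perp .
\end{equation}
These integrals and \eqref{moment} are bounded, and the last integral in \eqref{ends} tends to zero. It remains to prove that they have expansions. The stated limits then follow, with $2|D|A_*$ equal to the limit of the third integral.

\smallskip
\textbf{Step 2. Two classes of functions.}
All functions below are holomorphic in the parameters $(x,A,B,m,\sigma)$, and all estimates are uniform in them. Let $\cE$ be the algebra of holomorphic functions on $Q$ which for every $K$ are, up to $O(e^{-K\Re t})$, finite sums $\sum g_{\nu,i}t^ie^{-\nu t}$ with $\nu\ge0$. It contains $W(x,e^{-t})$, $e^{-t|D|}A$, and the exponentials of its bounded elements. It is stable under taking primitives and under
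\[
g\mapsto\int_0^te^{-(t-t')|D|}g^\perp dt',\qquad g\mapsto\int_t^\infty e^{-(t'-t)|D|}g^\perp dt'.
\]
To see this to order $K$, integrate the finitely many modes with frequency at most $K+1$ explicitly. On the other modes, invert $|D|\pm\nu$ for each term with $\nu\le K$. The remainder loses only a power of $t$.

Let $\cP$ be the class of functions of $(t,L)$, $t\in Q_L$, which for every $K$ are, up to $O(e^{-K\Re L})$, finite sums of terms
\begin{equation}\label{terms}
L^ie^{-\nu L}\big(g(t)+k(L-t)\big),\qquad\nu\ge0,\quad g,k\in\cE .
\end{equation}
This class is an algebra. Indeed, expand both factors of $g(t)k(L-t)$ to order $K$, keeping the exponents at most $K$. The product of the two remainders is $O(e^{-K\Re L})$. In every other product, the identity $e^{-\nu t}e^{-\nu(L-t)}=e^{-\nu L}$ removes the more slowly decaying exponential. Writing $\int_t^L=\int_t^\infty-\int_L^\infty$ on the nonzero modes, we see that $\cG\cP\subset\cP$. In the same way \eqref{ends} and \eqref{moment} have expansions if $f,\varphi\in\cP$.

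In \eqref{terms} we may take $k$ exponentially decaying, by moving its polynomial part into $g$, and we may use one term for each $(\nu,i)$. Then an element of $\cP$ which is $O(e^{-K\Re L})$ has only terms with $\nu\ge K$. To check this, consider the terms with the least $\nu$, and let $L\to\infty$ first with $t$ fixed and then with $L-t$ fixed.

\smallskip
\textbf{Step 3. The solution belongs to $\cP$.}
Let $\cG_\infty$ be the operator $\cG$ with $L=\infty$, acting on $Q$. By contraction there is a bounded solution of
\[
g_0=e^{-t|D|}A+\cG_\infty p,\qquad p=me^{-2\beta t}W(x,0)e^{g_0}.
\]
Because of the factor $e^{-2\beta t}$, an expansion of $g_0$ to order $K$ yields one to order $K+\beta$. Hence $g_0\in\cE$. Put $\cT\psi=\cG(p\psi)$ and $\cT_\infty\psi=\cG_\infty(p\psi)$. Then $\|\cT_\infty\|\le1/2$, and the same argument shows that $(1-\cT_\infty)^{-1}$ preserves the bounded elements of $\cE$.

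Let $\varphi_0=g_0(t)+e^{-(L-t)|D|}B$. We have
\[
me^{-2\beta t}W(x,e^{t-L})e^{\varphi_0}-p=O(e^{-\beta_0\Re L}),
\]
and therefore $\cF(\varphi_0)-\varphi_0=O(e^{-\kappa\Re L})$.

Suppose that $\tilde\varphi\in\cP$ satisfies $\tilde\varphi-\varphi_0=O(e^{-\kappa\Re L/2})$, and that $R=\cF(\tilde\varphi)-\tilde\varphi=O(e^{-K\Re L})$ with $K\ge\kappa$. Expanding $e^{\tilde\varphi-\varphi_0}$ shows that $R\in\cP$. Write $R$ in the form \eqref{terms}, and expand each $k$ to order $\beta$. This gives
\[
pR=\sum_{\nu\ge K}L^ie^{-\nu L}f_{\nu,i}(t)+O(|L|^Ce^{-(K+\beta)\Re L}),
\]
with finitely many $f_{\nu,i}\in\cE$, all of which are $O(e^{-\beta\Re t/2})$. Put
\[
\psi=R+\sum L^ie^{-\nu L}(1-\cT_\infty)^{-1}\cG_\infty f_{\nu,i}\in\cP .
\]
On functions which are $O(e^{-\beta\Re t/2})$, the operators $\cG$ and $\cG_\infty$ differ by $O(|L|^Ce^{-\beta\Re L/2})$. Hence
\[
\psi=O(|L|^Ce^{-K\Re L}),\qquad(1-\cT)\psi=R+O(e^{-(K+\kappa)\Re L}).
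\]
Between $\tilde\varphi$ and $\tilde\varphi+\psi$ the derivative of $\cF$ is $\cT+O(|L|^Ce^{-\kappa\Re L/2})$. So $\tilde\varphi+\psi$ satisfies the same assumptions as $\tilde\varphi$, with $K+\kappa/4$ in place of $K$.

We thus obtain approximate solutions in $\cP$ of every order. Since $\cF$ is a contraction, $\varphi\in\cP$, and then $f\in\cP$.
\end{proof}

We now show that the necks of a bubbling sequence are of this form. Near a blowup point choose an analytic $\psi$ with $\Delta_g\psi=1$, and replace $u$ by $u-\rho\psi$. In a conformal coordinate the equation becomes
\begin{equation}\label{local}
\Delta u+|z|^{2\alpha}V(\rho,a,z)e^u=0,
\end{equation}
with $V$ positive and analytic. Put $\beta=1+\alpha$. With $z_n,\varepsilon_n$ as in Theorem \ref{TA} and a small $r>0$, the \emph{neck} is the annulus $\varepsilon_n/r\le|z-z_n|\le r$. We parametrize it by
\[
z=z_n+re^{t-L+i\theta},\qquad0\le t\le L=\log(r^2/\varepsilon_n).
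\]
Put $v=u+2\beta\log|z-z_n|$, and define $m$ and $\varphi$ by
\[
v=\log m-2\beta t+\varphi,\qquad\bar\varphi(0)=0 .
\]
Then $\varphi$ solves \eqref{neck} with $W=V(\rho,a,z_n+r\zeta(\cos\theta,\sin\theta))$. This function is holomorphic in $(\rho,a,z_n,\zeta)$, with a bound independent of small $r$.

In case (b) of Theorem \ref{TA} there are $\alpha+1$ further necks, around the points $\zeta_j$. They are defined in the same way from $U_n$, with $\beta=1$ and with the analytic coefficient $|\zeta|^{2\alpha}V(\rho,a,\varepsilon_n\zeta)$ in place of $V$.

\begin{lem}\label{apriori}
If $r$ is small, then in every neck and for large $n$ we have $\|A\|,\|B\|,m<\delta/2$ and $\sup\|\varphi\|_E\le1$. Moreover $A$, $B$, $m$ converge, and $\sigma\to0$.
\end{lem}

\begin{proof}
Write $o_r(1)$ for quantities which tend to zero when first $n\to\infty$ and then $r\to0$. By Theorem \ref{TA}, the mass in the neck is $o_r(1)$, and the mass enclosed by its inner circle is $8\pi\beta+o_r(1)$. The explicit limits at the two ends show, through \eqref{data}, that $A$, $B$, $m$ converge and are $o_r(1)$.

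The divergence theorem gives $\bar v_t=-2\beta+o_r(1)$, so $e^{\bar v}\le me^{-\beta t}$. On the nonzero modes the kernel of $\cG$ is $-\frac1{2\pi}\log|1-e^{-|t|+i\theta}|$. Since $\|f\|_{L^1}$ is small, Jensen's inequality, used as in \cite{BM}, bounds $\int_{S^1}e^{2|\varphi^\perp|}d\theta$ uniformly in $t$. Hence
\[
\|f(t)\|_{L^2(S^1)}\le Cme^{-\beta t}.
\]
The operator $|D|^{-1}e^{-s|D|}$ maps functions of mean zero from $L^2$ to $H^{3/2}$ with norm at most $C(1+s^{-1/2})e^{-s}$. So $\|\varphi^\perp\|_E=o_r(1)$. At $t=L/2$ we also have $\|\nabla\varphi^\perp\|_{L^2(S^1)}=O(Le^{-\beta_0L/2})$.

To control the slope we use the Pohozaev identity. The function $v$ is defined for $-\infty<t\le L$, and
\[
\mathsf P(t)=\int_{S^1}\Big(\tfrac12v_t^2-\tfrac12v_\theta^2+We^v\Big)d\theta
\]
satisfies $\mathsf P(-\infty)=4\pi\beta^2$ and $\mathsf P'=\int W_te^v\,d\theta$. Since $W_t=O(e^{t-L})$ and the total mass is bounded, $\mathsf P(L/2)=4\pi\beta^2+O(e^{-L/2})$. Therefore $\bar v_t(L/2)^2=4\beta^2+O(e^{-\beta_0L/2})$. As $\bar v_t<0$, we get $\bar\varphi_t(L/2)=O(e^{-\beta_0L/2})$. By the bound for $f$, the same holds for $\bar\varphi_t(L)$. Thus $\sigma\to0$ and $\bar\varphi=o_r(1)$.
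\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

A \emph{chart} is a set $V$, defined in a cell by finitely many equations and weak inequalities from an algebra $\cR$, together with a map $V\to\cS$ along which $\rho$, $a$ and all the $\hat u_i$ are given by elements of this one algebra. Charts need not be injective.

\begin{prop}\label{cover}
Finitely many charts cover $\cS$.
\end{prop}

\begin{proof}
\textbf{Step 1. The matching system.}
Take a bubbling sequence as in Theorem \ref{TA}, and fix a rational $r$ as in Lemma \ref{apriori}. Removing the necks leaves finitely many \emph{pieces}. The main piece is $M$ with a disc removed around each blowup point. In case (a) there is also a rescaled disc $|\zeta|\le1/r$. In case (b) there are a rescaled disc with $\alpha+1$ holes, and $\alpha+1$ discs which are rescaled twice.

On each piece $P$ write the rescaled solution as $\log\mu_P+v_P$, where $v_P$ converges. We take $\mu_P=1$ on the discs without holes, and $\mu_P\to0$ on the other pieces. The equation is
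\begin{equation}\label{piece}
\Delta_gv_P+\rho(\mu_PHe^{v_P}-1)=0\qquad\text{or}\qquad\Delta v_P+\mu_P|\zeta|^{2\alpha}V_Pe^{v_P}=0 .
\end{equation}
The coefficient $V_P$ is analytic in $\zeta$, $\rho$, $a$ and in the centers $z_0$ and scales $\varepsilon$ of the rescalings, also at $\varepsilon=0$.

A hole around a regular point has a variable center $z_0$. We fix it by pulling back with $z\mapsto z+\chi(z)(z_0-z_*)$. Here $z_*$ is a rational point close to the limit of the centers, and $\chi$ is a cutoff function equal to $1$ near the hole. As the data are analytic, the new coefficients are holomorphic in $z_0$.

Choose $s\in(1,2]$ with $|z|^{2\alpha_j}\in L^s_{\rm loc}$ for all $j$. We take $v_P$ in the space of $W^{2,s}$ functions which are $H^2$ outside small neighborhoods of the sources. The equation takes values in the corresponding space of $L^s$ and $L^2$ functions. To be precise, we require the $H^2$ and $L^2$ conditions after multiplication by a fixed cutoff function.

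Consider a neck with inner piece $Q$ and outer piece $P$, and let $\varphi$ be given by Lemma \ref{necklem}. Let $\varrho$ be the radial variable. With two more scalar unknowns $d_\pm$, the matching conditions are
\begin{equation}\label{match}
\begin{aligned}
&v_Q=\varphi(0)+d_-,&&\varrho\,\partial_\varrho v_Q=\varphi_t(0)-4\beta&&\text{on }|\zeta|=1/r,\\
&v_P=\varphi(L)+d_+,&&\varrho\,\partial_\varrho v_P=\varphi_t(L)-4\beta&&\text{on }|z-z_0|=r,\\
&m=\mu_Qr^{-2\beta}e^{d_-},&&me^{-2\beta L}=\mu_Pr^{2\beta}e^{d_+},&&\varepsilon=r^2e^{-L}.
\end{aligned}
\end{equation}
On the main piece $v_P$ is replaced here by $v_P-\rho\psi$.

Let $x$ collect $\rho$, $a$, the $v_P$, the variable $\mu_P$, and the quantities $z_0,\varepsilon,A,B,m,\sigma,d_\pm$ of all necks. Let $L$ collect the neck lengths. Then \eqref{piece} and \eqref{match} form a system $\mathcal M(x,L)=0$. By Lemma \ref{apriori} our sequence gives solutions $(x_n,L_n)$, and along a subsequence $x_n\to x_\infty$ and all neck lengths tend to infinity. By Lemma \ref{necklem}, $\mathcal M$ is real and almost regular on a box centered at $x_\infty$.

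Conversely, take a real solution in this box. Starting from the discs without holes, the last line of \eqref{match} shows that all $m$, $\mu_P$ and $\varepsilon$ are positive. It also shows that their logarithms are affine functions of the $L_j$ and the $d_\pm$. The Cauchy data match, so the pieces and necks glue to a solution of the equation in \eqref{eq}. The normalization follows by integration, since $\rho>0$.

\smallskip
\textbf{Step 2. Reduction to finite dimension.}
We have $\mathcal M_\infty(x_\infty)=0$, and we claim that $D\mathcal M_\infty(x_\infty)$ is Fredholm. We may ignore finitely many scalar variables and equations. We may also ignore the derivatives of the exponential terms in \eqref{piece} and of $A_*$, which are compact. By Lemma \ref{necklem}, what remains after eliminating $A$ and $B$ is, on each piece,
\[
v\mapsto\big(\Delta v,\ (\partial_\nu v+|D|v)|_{\partial P}\big).
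\]
Here $\partial_\nu=\pm\varrho\,\partial_\varrho$ is the outward derivative. The Dirichlet-to-Neumann map of $P$ is $|D|$ plus a compact operator from $H^{3/2}$ to $H^{1/2}$. This proves the claim.

Split off the kernel and cokernel. Since $\mathcal M-\mathcal M_\infty=O(e^{-c\min\Re L_j})$, the Lyapunov--Schmidt equation is a uniform contraction on a sufficiently small box. By Lemma \ref{ift}, the solutions with $x$ near $x_\infty$ and all $L_j$ large are exactly
\[
x=x(\eta,L),\qquad F(\eta,L)=0 .
\]
Here $\eta$ and $F$ are finite-dimensional, and $x$ and $F$ are real and almost regular. We restrict to a cell and impose $\rho\le\bar\rho$ and $a\in\mathcal A$.

This is a chart. Indeed, all the $e_i$ extend holomorphically to one complex neighborhood of $M$ \cite{BdM}, and we take $r$ and the box small in terms of this neighborhood. The contribution of a piece to $\hat u_i$ is then an affine function of $L$ with coefficients holomorphic in $x$. The contribution of a neck is a combination, with coefficients of the same kind, of \eqref{moment} and of the same integral with $\varphi$ replaced by $1$ or $t-L$. So $\hat u_i\in\cR$, on a box independent of $i$.

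For a convergent sequence in $\cS$, the ordinary analytic Lyapunov--Schmidt reduction of \eqref{eq} in $W^{2,s}(M)$ gives a chart without neck variables.

\smallskip
\textbf{Step 3. A finite cover.}
We take the conformal coordinates from a countable atlas which contains coordinates centered at the $q_j$. We also take the functions $\psi$ and the cutoffs from countable families. Then only countably many systems $\mathcal M$ occur. For each of them the possible limits $x_\infty$ lie in a separable space. So countably many of the neighborhoods obtained in Step 2 cover all these limits. We obtain countably many charts such that every sequence in $\cS$ has a subsequence lying in one of them. If no finite subfamily covered $\cS$, a sequence whose $n$-th term lies outside the first $n$ charts would contradict this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take two charts, and let $\cR$ be the algebra on the product of their boxes. Two of their points represent the same element of $\cS$ exactly when the differences of $\rho$, of $a$ and of all the $\hat u_i$ vanish. By Lemma \ref{cons}(a), finitely many of these equations imply the others. There are finitely many pairs of charts, so $\Theta$ is injective for some $n_0$.

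The map $\Theta$ is continuous. It is proper by Theorem \ref{TA}, since $\hat u_0\to-\infty$ along bubbling sequences. So it is a homeomorphism onto a closed set. This set and the graphs of the $\hat u_i$ over it are finite unions of images of charts. They are definable by Corollary \ref{omin}.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S6}

We use four standard properties of o-minimal structures \cite{vdD}. A definable function of one variable is piecewise continuous, and piecewise constant or strictly monotone. A point in the closure of a definable set is the limit of a definable path in the set. A definable set is homeomorphic to a finite union of open simplices. A continuous definable map is definably trivial over each member of a finite definable partition of its target.

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Apply triviality and triangulation to the projection of $\Theta(\cS)$ to $(\rho,a)$. The set $\cS(\rho,a)$ is locally a finite-dimensional real analytic set, so it is locally connected by piecewise $C^1$ arcs. Hence $I_\rho$ is constant on its components.

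(ii) Apply triviality to the projection to $\rho$. Add to the partition the finitely many values $\sum_{p\in\Sigma}8\pi(1+\alpha_p)\le\bar\rho$, so that the remaining fibers are compact. The isolated points of the fiber give definable branches. At an end of a branch every $\hat u_i$ has a limit, which may be $-\infty$ for $i=0$. If $\hat u_0$ stays bounded, the branch converges because $\Theta$ is a closed embedding. Otherwise it blows up. If $\mu_i$ is the eigenvalue of $e_i$, then
\begin{equation}\label{mom}
\int_M\rho He^ue_i\,d\mu=\mu_i\hat u_i,\qquad i\ge1,
\end{equation}
so the limit measure is unique.

(iii) The possible limit measures form finitely many families $\sum c_j\delta_{p_j}$, with fixed weights and with $(p_j)$ in a compact analytic manifold. Equality of two such measures is a system of analytic equations, one for each $e_i$. By Noetherianity and compactness finitely many of them suffice. Increase $n_0$ accordingly. By \eqref{mom}, the points
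\[
\big(\rho,(1+\hat u_0^2)^{-1},\hat u_1,\dots,\hat u_{n_0}\big)
\]
converge along the given sequence, and their second coordinate tends to zero. Choose a definable path of solutions along which they have the same limit. It blows up, and each of its limit measures has the same first $n_0+1$ moments as $\nu$. So each of them equals $\nu$. Near the end of the path, $\rho$ is constant or strictly monotone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By the moving plane argument of Ma--Wei \cite{MW}, solutions $w$ with $\rho\le\bar\rho$ are uniformly bounded in a fixed neighborhood of $\partial\Omega$. So Theorem \ref{TA} holds with the Dirichlet Green's function, with $\hat u_0$ in place of $\bar u$, and with blowup points in a fixed compact set.

Only the main piece changes. There we take $v_P=w$, $\mu_P=e^{\hat u_0}$ and $\psi=0$. We impose $w=0$ on $\partial\Omega$ and the scalar equation $\int_{\partial\Omega}\partial_\nu w=-\rho$. The Fredholm property is unaffected, and analyticity is needed only near the blowup points. For $i\ge1$ the $\hat u_i$ are the integrals of $\rho He^u$ against the functions $\int_\Omega G(\cdot,y)e_i(y)\,dy$. These are analytic in $\Omega$ and separate measures, so they take the place of the $e_i$ in \eqref{mom}. The remaining arguments are unchanged.

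For the last statement, map $\Omega$ conformally onto the unit disc. The equation becomes $-\Delta w=\lambda Ve^w$, with $V$ smooth and positive up to the boundary. For $\rho=\lambda\int Ve^w$, the Pohozaev identity gives
\[
\frac{\rho^2}{4\pi}\le\frac12\int_{\partial\DD}(\partial_\nu w)^2\le\lambda\int_\DD(2V+z\cdot\nabla V)e^w\le C\rho .
\]
So all solutions belong to $\cS$ if $\bar\rho$ is large. The exponential function is definable by Corollary \ref{omin}. Hence so is $\lambda=\rho e^{\hat u_0}$, and we apply triangulation and triviality once more.
\end{proof}

\end{document}
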